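\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\Q{{\mathbb Q}}
\def\T{{\mathbb T}}\def\E{{\mathbb E}}
\def\bfa{{\mathbf a}}\def\bfe{{\mathbf e}}\def\bfh{{\mathbf h}}
\def\bfalp{{\boldsymbol\alpha}}\def\bfbet{{\boldsymbol\beta}}
\def\calS{{\mathcal S}}\def\calZ{{\mathcal Z}}
\def\grJ{{\mathfrak J}}\def\grS{{\mathfrak S}}
\def\grP{{\mathfrak P}}\def\grp{{\mathfrak p}}
\def\eps{\varepsilon}\def\lam{\lambda}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{\,{\rm d}}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Subconvexity in general diagonal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When $k\ge 3$ and $s=k(k+1)$, we obtain an asymptotic formula for the number of integral solutions of the system
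\[
\sum_{i=1}^s c_{ij}x_i^j=h_j\quad (1\le j\le k),
\]
with $1\le x_i\le X$. The formula is uniform in $\bfh$, and holds for all coefficients outside an explicit hypersurface. A local-global principle therefore holds at the convexity barrier for general systems of this shape, in every degree. We prove the same for one diagonal cubic and two linear equations in ten variables. The minor arcs are handled by showing that Weyl sums of degree at least three are Gowers uniform as functions of their linear coefficient.
\end{abstract}
\maketitle

\section{Introduction}
A system of diagonal equations of total degree $K$, in $s$ variables of size $X$, is expected to have about $X^{s-K}$ solutions. The generating function in the circle method typically has size $X^{s/2}$, so an argument that takes absolute values on the minor arcs needs $s>2K$. This is the \emph{convexity barrier}. For systems with one equation of each degree $1,\ldots,k$, the asymptotic formula for $s>2K$ follows from Vinogradov's mean value theorem \cite{BDG,Woo2016,Woo2019}, whatever the non-zero coefficients may be. Wooley \cite{Woo2023a,WooHK,WooL} has reached $s=2K$ for systems in which a single translation acts on all the variables at once. A general choice of coefficients destroys this symmetry. Our purpose is to show that the barrier can be broken nonetheless.

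Let $k_1,\ldots,k_r$ be natural numbers, and put $K=k_1+\ldots+k_r$ and $s=2K$. Fix integers $c_{ij}$. When $\bfh\in\Z^r$, let $B(X;\bfh)$ be the number of integral solutions of
\begin{equation}\label{1.1}
\sum_{i=1}^s c_{ij}x_i^{k_j}=h_j\quad(1\le j\le r)
\end{equation}
with $1\le x_i\le X$. Write $e(z)=e^{2\pi iz}$ and $P_i(x;\bfalp)=\sum_jc_{ij}\alpha_jx^{k_j}$, and define
\[
I_i(\bfbet)=\int_0^1e(P_i(\gamma;\bfbet))\d\gamma,\qquad
S_i(q,\bfa)=\sum_{x=1}^qe(P_i(x;\bfa/q)).
\]
The singular integral and singular series are then
\begin{align*}
\grJ(\bfh)&=\int_{\R^r}\prod_{i=1}^sI_i(\bfbet)\,
e\Bigl(-\sum_j\beta_jh_jX^{-k_j}\Bigr)\d\bfbet,\\
\grS(\bfh)&=\sum_{q=1}^\infty
\sum_{\substack{1\le\bfa\le q\\(q,a_1,\ldots,a_r)=1}}
q^{-s}\prod_{i=1}^sS_i(q,\bfa)\,e(-\bfa\cdot\bfh/q).
\end{align*}

\begin{theorem}\label{thm1}
Let $k\ge3$, and take $(k_1,\ldots,k_r)=(1,2,\ldots,k)$, so that $s=k(k+1)$. Suppose that the coefficients $c_{ij}$ are non-zero, and that
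\begin{equation}\label{1.2}
\sum_{j=1}^{k-1}(-1)^j\binom{k-2}{j-1}
\frac{c_{i,j+1}\,c_{1j}}{c_{ij}\,c_{1,j+1}}\ne0\quad(2\le i\le s).
\end{equation}
Then $\grJ(\bfh)$ and $\grS(\bfh)$ converge absolutely, and uniformly in $\bfh$ one has
\begin{equation}\label{1.3}
B(X;\bfh)=\grJ(\bfh)\grS(\bfh)X^{s-K}+o(X^{s-K}).
\end{equation}
\end{theorem}

The hypotheses define a non-empty Zariski open set, containing for example the point $c_{ij}=i^{j^2}$. Any variable may of course be labelled as the first. When $k=3$, the theorem concerns a cubic, a quadratic and a linear equation in twelve variables, and \eqref{1.2} asks only that one of the twelve numbers $c_{i1}c_{i3}/c_{i2}^2$ differ from all the others.

The hypotheses are unaffected by changing the signs of variables. Summing over orthants, we see that when $\bfh=\mathbf 0$ there are $(C+o(1))X^K$ solutions with $|x_i|\le X$, where $C$ is the product of local densities. As usual, one has $C>0$ if there is a non-singular solution over each completion of $\Q$. Thus the non-singular Hasse principle holds for these systems.

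The earlier conclusions with $s=k(k+1)$ concern the inhomogeneous cubic Vinogradov system \cite{Woo2023a}, the Hilbert--Kamke problem \cite{WooHK}, and lines through a point on a diagonal hypersurface \cite{WooL}. See also \cite{Woo2023b} for inhomogeneous Vinogradov systems of higher degree. In each case $c_{ij}=u_iv_i^j$ for suitable $u_i$ and $v_i$, and every sum in \eqref{1.2} vanishes. Our theorem therefore complements these results. It does not cover Vinogradov's mean value itself at the critical exponent, and our method gives no rate for the error term in \eqref{1.3}.

The same ideas apply when the quadratic equation is replaced by a second linear one.

\begin{theorem}\label{thm2}
Take $(k_1,k_2,k_3)=(1,1,3)$, so that $s=10$. Suppose that $c_{i3}\ne0$ for all $i$, and that $c_{i1}c_{j2}\ne c_{i2}c_{j1}$ whenever $i\ne j$. Then the conclusion of Theorem \ref{thm1} holds.
\end{theorem}

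Br\"udern and Wooley \cite{BW} obtained an asymptotic formula for a special system of this shape. Eliminating the linear equations in Theorem \ref{thm2} gives the non-singular Hasse principle for cubic forms in \emph{eight} variables of the type $a_1\ell_1^3+\ldots+a_{10}\ell_{10}^3$. Here the $a_i$ are non-zero integers, and any eight of the rational linear forms $\ell_i$ are independent. For comparison, Hooley's treatment of non-singular cubic forms is unconditional in nine variables \cite{Hoo1}, and assumes a Riemann hypothesis in eight \cite{Hoo2}.

To prove Theorem \ref{thm1}, we retain the shifts of \cite{Woo2012,Woo2023a}, but apply them to one variable at a time. Each Weyl sum is then almost invariant under its own unipotent transformation of the torus. These transformations do not commute, and \eqref{1.2} ensures that certain iterated commutators are non-trivial translations of $\alpha_1$. An induction of the kind introduced by Bergelson \cite{Ber}, and used for nilpotent groups by Leibman \cite{Lei1}, then bounds the minor arc integral by a Gowers norm \cite{Gow} of a single Weyl sum, regarded as a function of $\alpha_1$. This norm has too high an order to be estimated by moments, so we use the structure theorem of Host and Kra \cite{HK1}. The point is that the distribution of a Weyl sum is unchanged when its cubic coefficient is translated, whereas the corresponding operation disperses any nilsequence.

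This argument saves only a factor $o(1)$, so the usual losses of $X^\eps$ must be avoided. We deal with this in \S\S2 and 3, where large values are estimated. Uniformity is proved in \S4 and applied in \S5. The proof of Theorem \ref{thm1} is assembled in \S\S6 and 7, and that of Theorem \ref{thm2} in \S8.

Throughout, $X$ is a large integer, $\T=\R/\Z$, and $\bfe_j$ is the $j$-th coordinate vector. Statements involving $\eps$ hold for every $\eps>0$. Implicit constants may depend on $\eps$, the degrees and the coefficients, but never on $\bfh$. We write $\|\theta\|$ for the distance from $\theta$ to $\Z$, and $z^{[A]}=z\min\{1,A/|z|\}$ for the truncation of a complex number. Finally, we put
\[
F_i(\bfalp)=X^{-1/2}\sum_{1\le x\le X}e(P_i(x;\bfalp)),
\]
so that
\begin{equation}\label{1.4}
B(X;\bfh)=X^K\int_{\T^r}F_1\cdots F_s\,e(-\bfalp\cdot\bfh)\d\bfalp.
\end{equation}
The hypotheses of Theorem \ref{thm1} are in force in \S\S2, 3 and 5.

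\section{An auxiliary large values estimate}
Vinogradov's mean value theorem bounds the measure of the set where $|F_i|>\lam$ by $X^\eps\lam^{-s}$. We need $\lam^\eps$ in place of $X^\eps$. The argument is in the spirit of refined decoupling \cite{GIOW}, and its input is the following case of \cite[Corollary 3.2]{Woo2019}.

Fix a prime $p>k$, let $n$ be large, and put $m=\lceil n/k\rceil$. Given complex numbers $a_\xi$ indexed by residues modulo $p^n$, write
\[
g(\bfbet)=\sum_\xi a_\xi e(\beta_1\xi+\ldots+\beta_k\xi^k)
\quad\text{and}\quad \rho^2=\sum_\xi|a_\xi|^2.
\]
Define $g_\zeta$ and $\rho_\zeta$ likewise, with the restriction $\xi\equiv\zeta\pmod{p^m}$. Then
\begin{equation}\label{2.1}
\rho^{2-s}\,\E_\bfbet|g(\bfbet)|^s\ll p^{n\eps}
\sum_{\zeta\bmod p^m}\rho_\zeta^{2-s}\,\E_\bfbet|g_\zeta(\bfbet)|^s.
\end{equation}
The average is over $\bfbet\in(p^{-n}\Z/\Z)^k$, and a term is interpreted as $0$ when its coefficients all vanish.

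\begin{lemma}\label{lem2.1}
Let $f(\bfalp)=\sum_xe(\alpha_1x+\ldots+\alpha_kx^k)$, where $x$ runs over $Y$ consecutive integers. Then for $\lam\ge1$ one has
\[
\mes\{\bfalp\in\T^k:|f(\bfalp)|>\lam Y^{1/2}\}\ll\lam^{\eps-s}.
\]
In particular, one has $\|f\|_u\ll_uY^{1/2}$ for $1\le u<s$.
\end{lemma}

\begin{proof}
Let $f_\xi$ be the part of $f$ with $x\equiv\xi\pmod{p^n}$, and put $S^2=\sum_\xi|f_\xi|^2$. Let $\Theta(n)$ be the least number for which
\[
\int_{\T^k}|f|^sS^{2-s}\d\bfalp\le\Theta(n)Y
\]
holds for all intervals of summation. It is finite, by Cauchy's inequality.

Apply \eqref{2.1} with $a_\xi=f_\xi(\bfalp)$. Then $g(\bfbet)=f(\bfalp+\bfbet)$ and $\rho=S(\bfalp)=S(\bfalp+\bfbet)$, and similarly for $g_\zeta$ and $\rho_\zeta$. Now integrate over $\bfalp$. In the term indexed by $\zeta$, the substitution $x=\zeta+p^my$ changes the coefficients by a surjective, and hence measure preserving, endomorphism of $\T^k$. This term is therefore at most $\Theta(n-m)$ times the number of $x$ in the class $\zeta$. Hence
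\[
\Theta(n)\ll p^{n\eps}\Theta(n-\lceil n/k\rceil).
\]
After $O(\log n)$ iterations, we obtain $\Theta(n)\ll p^{n\eps}$.

By orthogonality, one has $\int(S^2-Y)^2\d\bfalp\le2Y^2p^{-n}$. Thus $S^2\le2Y$ outside a set of measure $2p^{-n}$, and the measure in question is $O(p^{-n}+\lam^{-s}p^{n\eps})$. It remains to choose $n$ with $p^n\asymp\lam^s$.
\end{proof}

\section{Shifts and simultaneous large values}
By a \emph{generator} we mean a strictly upper triangular $k\times k$ matrix $N$ with entries in $k!\,\Z$. For $t\in\Z$, the matrix $e^{tN}$ is then integral, and acts as an automorphism of $\T^k$. The \emph{level} $\ell(N)$ is the index of the first non-zero superdiagonal of $N$, with $\ell(0)=\infty$. Note that $\ell([M,N])\ge\ell(M)+\ell(N)$. The generators of level $k-1$ are multiples of the matrix $E$ defined by $E\bfalp=\alpha_k\bfe_1$, and $E$ commutes with every generator.

Put $D=k!\prod_{i,j}|c_{ij}|$. Let $N_i$ be the generator whose $(j,j+1)$ entry is $D(j+1)c_{i,j+1}/c_{ij}$, and whose other entries vanish. Taylor's formula gives
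\[
P_i(x+Dt;\bfalp)=P_i(Dt;\bfalp)+P_i(x;e^{tN_i}\bfalp).
\]
Consequently the operators
\[
V_{i,t}\phi(\bfalp)=e(P_i(Dt;\bfalp))\,\phi(e^{tN_i}\bfalp)
\]
satisfy $V_{i,t}V_{i,t'}=V_{i,t+t'}$, and $V_{i,t}$ moves the range of summation in $F_i$ by $Dt$. By Lemma \ref{lem2.1}, therefore,
\begin{equation}\label{3.1}
\|V_{i,t}F_i-F_i\|_u\ll_u(|t|/X)^{1/2}\quad(1\le u<s).
\end{equation}

Write $\ad M=[N_1,M]$. On expanding $\ad^{k-2}N_i$ by the binomial theorem, one finds that its $(1,k)$ entry is a non-zero multiple of the sum in \eqref{1.2}. Our hypothesis thus states that
\begin{equation}\label{3.2}
\ad^{k-2}N_i\ne0\quad(2\le i\le s).
\end{equation}
We also note that when $\ell(A)\ge j$ and $\ell(A')\ge j+1$, the commutator expansion gives
\begin{equation}\label{3.3}
e^{-h(N_1+A)}(N_1+A')e^{h(N_1+A)}=N_1+A'+h\ad A+A'',
\qquad \ell(A'')\ge j+2.
\end{equation}
Given $H\in\mathbb N$, we write $\E_t$ for the average over $1\le t\le H$, and $\E_h$ for the average over $h=t'-t$ with $1\le t,t'\le H$.

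Our first use of the shifts shows that two of the sums are seldom large together.

\begin{lemma}\label{lem3.1}
Let $0<\tau<1/2$. There is a number $c>0$ such that, for $1\le\lam\le X^{1/2-\tau}$,
\[
\mes\{\bfalp\in\T^k:|F_1(\bfalp)|>\lam,\ |F_2(\bfalp)|>\lam\}\ll_\tau\lam^{-s-c}.
\]
\end{lemma}

\begin{proof}
We may suppose $\lam$ to be large. Put $\eta=\tau/(2k)$, $c=2^{-k-1}\eta$ and $H=\lfloor X\lam^{-\eta}\rfloor$. By Lemma \ref{lem2.1}, the function
\[
w_i=\min\bigl\{1,\max\{0,2\lam^{-1}|F_i|-1\}\bigr\}
\]
vanishes outside a set of measure at most $\Xi$, where $\Xi\asymp\lam^{c-s}$. Write $v_i=\Xi^{-1/2}w_i$, so that $\|v_i\|_2\le1$. It suffices to prove that $\langle v_1,v_2\rangle\ll\lam^{-2c}$.

We have $|w_i\circ e^{tN_i}-w_i|\le2\lam^{-1}|V_{i,t}F_i-F_i|$. H\"older's inequality and \eqref{3.1}, with $u=s-c$, therefore show for $|t|\le H$ that
\begin{equation}\label{3.4}
\|v_i\circ e^{tN_i}-v_i\|_2^2\ll\lam^{-2}(H/X)\Xi^{-2/u}\ll\lam^{-\eta}.
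\end{equation}
Suppose that $v\ge0$ has norm at most $1$, and satisfies \eqref{3.4} for a generator $M$. Then $\langle v_1,v\rangle=\langle\E_tv_1\circ e^{tM},v\rangle+O(\lam^{-\eta/2})$, whence
\[
\langle v_1,v\rangle^2\le\E_h\langle v_1,v_1\circ e^{hM}\rangle+O(\lam^{-\eta/2}).
\]
Moreover, the function $v_1\circ e^{hM}$ satisfies \eqref{3.4} for the generator $e^{-hM}N_1e^{hM}$. We may therefore iterate, starting from $v=v_2$ and $M=N_2$. By \eqref{3.3}, the generator reached after $k-2$ steps is $N_1+\kappa h_1\cdots h_{k-2}E$, where $\kappa E=\ad^{k-2}N_2\ne0$. One further step, followed by \eqref{3.4}, gives
\begin{equation}\label{3.5}
\langle v_1,v_2\rangle^{2^{k-1}}\ll\lam^{-\eta/2}
+\Xi^{-1}\int_{\T^k}w_1\min\{1,\lam^{-2}W\}\d\bfalp,
\end{equation}
in which
\[
W(\bfalp)=\E_{h_1,\ldots,h_{k-1}}|F_1(\bfalp+\kappa h_1\cdots h_{k-1}\alpha_k\bfe_1)|^2.
\]
Let $\mathfrak B$ be the set on which $w_1>0$ and $W>\lam^{2-\eta}$. We claim that $\mes\mathfrak B\ll\lam^{-s-\eta}$. The right hand side of \eqref{3.5} is then $O(\lam^{-\eta/2})$, which proves the lemma.

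Put $\varpi(\theta)=\E_{h_1,\ldots,h_{k-1}}e(c_{11}\kappa h_1\cdots h_{k-1}\theta)$. Then $0\le\varpi\le1$, $\int_\T\varpi\le k/H$, and
\[
W(\bfalp)=X^{-1}\sum_{1\le x,y\le X}
e(P_1(x;\bfalp)-P_1(y;\bfalp))\,\varpi((x-y)\alpha_k).
\]
The terms with $x\ne y$ are orthogonal as functions of $(\alpha_1,\alpha_2)$, so $\|W-1\|_2^2\ll1/H$. This confirms the claim when $\lam\le X^{1/(s+1)}$.

Suppose then that $\lam>X^{1/(s+1)}$, and put $Q=X\lam^{(k+1)\eta-2}$. Outside a set $\mathfrak M$ of measure $O(Q^2X^{-k})$, Dirichlet's theorem supplies coprime $a$ and $q$ with $|\alpha_k-a/q|\le q^{-2}$ and $Q<q\le X^k/Q$. The divisor bound and \cite[Lemma 2.2]{Vau} then yield
\begin{align*}
W\le\sum_{|n|<X}\varpi(n\alpha_k)
&\ll H^{1-k}\Bigl(X^{k-1}+X^\eps\sum_{1\le n\ll X^{k-1}}\min\{X,\|n\alpha_k\|^{-1}\}\Bigr)\\
&\ll(X/H)^{k-1}X^{1+\eps}Q^{-1}\ll X^\eps\lam^{2-2\eta}.
\end{align*}
Hence $\alpha_k\in\mathfrak M$ throughout $\mathfrak B$. For each fixed $\alpha_k$, Vinogradov's mean value theorem of degree $k-1$ bounds the mean of $|F_1|^{k(k-1)}$ by $O(X^\eps)$. Thus
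\[
\mes\mathfrak B\ll Q^2X^{\eps-k}\lam^{-k(k-1)}
=X^\eps\lam^{2(k+1)\eta-s}(\lam^2/X)^{k-2}\ll\lam^{-s}X^{-\tau},
\]
and the claim follows in this case too.
\end{proof}

\section{Uniformity in the linear coefficient}
We first collect the facts from ergodic theory that we need. They may be found in \cite{HK1,HK2}, with \cite{Lei2} for orbit closures and \cite[\S3]{CFH} for non-ergodic systems. We use the same letter for a transformation and the operator that it induces.

A probability preserving system has seminorms defined by $|||\Phi|||_1=\|\E(\Phi|\mathcal I)\|_2$, where $\mathcal I$ is the invariant $\sigma$-algebra, and
\[
|||\Phi|||_{d+1}^{2^{d+1}}=\lim_{L\to\infty}L^{-1}\sum_{l=1}^L|||\Phi\,\overline{T^l\Phi}|||_d^{2^d}.
\]
It has factors $\calZ_d$ such that a bounded $\Phi$ is orthogonal to $L^2(\calZ_d)$ if and only if $|||\Phi|||_{d+1}=0$. A $\calZ_d$-measurable function remains so on almost every ergodic component.

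A $d$-step \emph{nilsystem} is a compact quotient $G/\Gamma$ of a $d$-step nilpotent Lie group by a discrete subgroup, with Haar measure and a translation $x\mapsto gx$. In an ergodic system, the factor $\calZ_1$ is generated by the eigenfunctions, while $\calZ_d$ is an inverse limit of $d$-step nilsystems and contains every such factor. Since the seminorms are unchanged by extension, a function orthogonal to $L^2(\calZ_d)$ is orthogonal to every $d$-step nilsystem in any joining.

In an ergodic nilsystem we take $G$ to be generated by $g$ and the identity component $G^0$. The terms $G_j$ of the lower central series are then connected for $j\ge2$, and $\Gamma\cap G_j$ is cocompact in $G_j$. On passing to a cover, we may also take $(G,\Gamma)$ from a fixed countable list. Indeed, we may suppose that $G=G^0\rtimes\Z$ with $G^0$ simply connected, and by Mal'cev's theory the pair is then determined by the finitely generated group $\Gamma$ and its map to $\Z$. Finally, every ergodic invariant measure on a nilsystem is the Haar measure on a closed orbit of a closed subgroup.

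For $z\in G$, put $S_z\phi(x)=\phi(zx)$. When $d\ge2$, we call a smooth function $\phi$ a \emph{nilcharacter} if $S_z\phi=\chi(z)\phi$ for all $z\in G_d$, where $\chi$ is a non-trivial character of $G_d/(\Gamma\cap G_d)$. For a continuous function $\psi$ on $G/\Gamma$, define
\[
C(\psi)=\sup_{y,z\in G}\sum_{n\in\Z}|\langle S_{yg^n}\psi,S_z\psi\rangle|,
\]
and note that $\|\psi\|_2^2\le C(\psi)$. The next lemma rests on the commutator argument classically used to determine the spectrum of a nilsystem (see \cite{Par}).

\begin{lemma}\label{lem4.1}
Let $\phi$ be a nilcharacter on an ergodic $d$-step nilsystem. Then $C(\phi)<\infty$, and there is a one-parameter subgroup $(y_v)$ of $G$ satisfying
\begin{equation}\label{4.1}
S_{y_v}T^n\phi=e(nv)T^nS_{y_v}\phi\quad(n\in\Z,\ v\in\R).
\end{equation}
\end{lemma}

\begin{proof}
The function $\chi([x,y])$ is a bicharacter on $G\times G_{d-1}$. Suppose that $\chi([g,y])=1$ on the identity component of $G_{d-1}$. Then the same holds on all of $G_{d-1}$, since this group is connected when $d\ge3$, and is generated by $g$ and $G^0$ when $d=2$. For $\gamma\in\Gamma\cap G_{d-1}$, the function $x\Gamma\mapsto\chi([x,\gamma])$ is therefore invariant, and so equals $1$ by ergodicity. Thus each character $\chi([x,\cdot\,])$ is trivial on a cocompact subgroup of $G_{d-1}$. Such characters form a discrete set, so $\chi([x,\cdot\,])$ is trivial for $x\in G^0$, and hence for all $x\in G$. This contradicts the non-triviality of $\chi$.

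We may therefore choose $(y_v)$ in $G_{d-1}$ so that $\chi([z,y_v])=e(b(z)v)$, where $b:G\to\R$ is a homomorphism with $b(g)=1$. Then $S_{y_v}S_z\phi=e(b(z)v)S_zS_{y_v}\phi$, which contains \eqref{4.1}. It also gives
\[
e(-b(z)v)\langle S_z\phi,\phi\rangle=\langle S_zS_{y_v}\phi,S_{y_v}\phi\rangle.
\]
Differentiating twice at $v=0$, we obtain $\langle S_z\phi,\phi\rangle\ll_\phi(1+|b(z)|)^{-2}$. Since $b(yg^nz^{-1})=n+b(y)-b(z)$, it follows that $C(\phi)<\infty$.
\end{proof}

Fix a smooth function $w$ with $0\le w\le1$, equal to $1$ on $[0,1/2]$ and supported in $[-1/8,5/8]$. Regard $m_t(u)=w(u)e(tu^3)$ as a function on $\T$. For any smooth function $m$ on $\T$, write $m(T)=\sum_n\widehat m(n)T^n$, an operator of norm at most $\sup|m|$.

\begin{lemma}\label{lem4.2}
Fix $\phi$ as in Lemma \ref{lem4.1}, and let $C>0$. Then $\langle m_t(T)\phi,\psi\rangle_\nu\to0$ as $t\to\infty$. The convergence is uniform over all ergodic nilsystems $G'/\Gamma'$, all ergodic joinings $\nu$ of $G/\Gamma$ with $G'/\Gamma'$, and all continuous $\psi$ on $G'/\Gamma'$ with $C(\psi)\le C$.
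\end{lemma}

\begin{proof}
The measure $\nu$ is the Haar measure on an orbit of a closed subgroup of $G\times G'$. The projection of this subgroup to $G$ acts transitively on $G/\Gamma$, and so contains $G^0$. Hence for each $v$ there is $y_v'\in G'$ such that $(y_v,y_v')$ preserves $\nu$.

Take a fixed smooth $w_0$, equal to $1$ on the support of $w$ and supported in $(-1/4,3/4)$, and put $n_l(u)=w_0(u)e(lu^2)$. Fix $M\in\mathbb N$. When $1\le l\le M$ and $v=l/(3t)$, one has
\[
m_t(u+v)=m_t(u)n_l(u)+O_M(1/t)\quad\text{and}\quad S_{y_v}\phi=\phi+O_{M,\phi}(1/t).
\]
The invariance of $\nu$ and \eqref{4.1} therefore give
\[
\langle m_t(T)\phi,\psi\rangle_\nu
=\langle S_{y_v}m_t(T)\phi,S_{y_v'}\psi\rangle_\nu
=\langle m_t(T)\phi,\psi_l\rangle_\nu+O_{M,\phi,C}(1/t),
\]
where $\psi_l=\overline{n_l}(T)S_{y_v'}\psi$.

By the second derivative test, every Fourier coefficient of $\overline{n_l}n_{l'}$ is $O((1+|l-l'|)^{-1/2})$. The definition of $C(\psi)$ thus shows that $\langle\psi_l,\psi_{l'}\rangle\ll C(1+|l-l'|)^{-1/2}$. Averaging over $l$ and applying Cauchy's inequality, we conclude that
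\[
\langle m_t(T)\phi,\psi\rangle_\nu\ll\|\phi\|_2C^{1/2}M^{-1/4}+O_{M,\phi,C}(1/t).
\]
The lemma follows because $M$ is arbitrary.
\end{proof}

We return to Weyl sums. Let $J$ be a finite set of natural numbers containing $1$ and $3$, and for $\bfalp=(\alpha_1,\bfalp')\in\T^J$ put
\[
F(\bfalp)=X^{-1/2}\sum_{1\le x\le X}e\Bigl(\sum_{j\in J}\alpha_jx^j\Bigr).
\]
Write $\partial_z\phi(\bfalp)=\phi(\bfalp)\overline{\phi(\bfalp+z\bfe_1)}$, and for $m\ge2$ define
\[
\|\phi\|_{U^m}^{2^m}=\int_{\T^m}\int_{\T^J}\partial_{z_1}\cdots\partial_{z_m}\phi\d\bfalp\d\mathbf z.
\]
Thus $\|\phi\|_{U^m}$ is the $L^{2^m}$ norm, over $\bfalp'$, of the Gowers norm of $\phi(\cdot,\bfalp')$. It is a norm, and it increases with $m$.

\begin{lemma}\label{lem4.3}
Fix $m\ge2$ and $0<\rho<1$. For large $X$ there is a function $\phi_X$ on $\T^J$, a trigonometric polynomial of degree at most $2X$ in $\alpha_1$, such that
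\[
|\phi_X|\le6/\rho,\qquad\|F-\phi_X\|_2\le6\rho,\qquad
\lim_{X\to\infty}\|\phi_X\|_{U^m}=0.
\]
\end{lemma}

\begin{proof}
Let $\eta>0$. It suffices to show that any sequence $X\to\infty$ has a subsequence on which the first two bounds can be met with $\|\phi_X\|_{U^m}\le3\eta$.

\emph{The limiting system.} Let $\Omega=\mathbb C^{\Z^2}$, let $T$ and $R$ be the two shifts, and let $Z(\omega)=\omega_{0,0}$. When $\bfalp$ is uniformly distributed, the law of the array
\[
\omega(\bfalp)_{n,t}=F\bigl(\bfalp+n(2X)^{-1}\bfe_1+t(2X)^{-3}\bfe_3\bigr)
\]
is invariant under $T$ and $R$. Distinct positive integers $x$ and $y$ are determined by $x-y$ and $x^3-y^3$, and so $\|F\|_4^4\le2$. Along a subsequence these laws therefore converge weakly, together with their second moments, to an invariant measure $\mu$. We have
\[
\langle T^nR^tZ,Z\rangle=2\int_0^{1/2}e(nu+tu^3)\d u,
\]
and consequently
\begin{equation}\label{4.2}
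R^tZ=m_t(T)Z.
\end{equation}

Let $\mu_\omega$ denote the ergodic components of $\mu$ under $T$. By the same orthogonality, the variance of $L^{-1}\sum_{l=1}^L\omega(\bfalp)_{l+n,0}\overline{\omega(\bfalp)_{l,0}}$ equals
\[
X^{-2}\sum_{x\ne y}\Bigl|L^{-1}\sum_{l=1}^Le\bigl(l(x-y)/(2X)\bigr)\Bigr|^2\ll1/L.
\]
This bound passes to the limit, so $\E(T^nZ\cdot\overline Z|\mathcal I)$ is constant. On almost every component, therefore, the spectral measure of $Z$ is uniform on $[0,1/2]$. In particular, $Z$ is orthogonal to $\calZ_1(\mu_\omega)$.

\emph{Orthogonality to the higher factors.} Let $d\ge2$, and suppose that $Z$ is orthogonal to $\calZ_{d-1}(\mu_\omega)$ for almost every $\omega$. Its projection to any $d$-step nilsystem factor then has no $G_d$-invariant part. Hence its projection $Z_d$ to $\calZ_d(\mu_\omega)$ is a limit in $L^2(\mu_\omega)$ of finite sums of nilcharacters.

For $C\in\mathbb N$, let $\mathcal A_C$ be the set of $\omega$ for which there is an ergodic joining $\nu$ of $(\Omega,\mu_\omega,T)$ with an ergodic $d$-step nilsystem, and a continuous function $\psi$ on the latter, such that
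\[
C(\psi)\le C\quad\text{and}\quad|\langle Z,\psi\rangle_\nu|\ge1.
\]
For each pair $(G,\Gamma)$ in our countable list, these are Borel conditions on $(\omega,g,\psi,\nu)$. Thus $\mathcal A_C$ is analytic, and hence measurable. If $Z_d\ne0$ in $L^2(\mu_\omega)$, then Lemma \ref{lem4.1} shows that $\omega\in\mathcal A_C$ for some $C$.

The map $R^t$ carries $\mu_\omega$ to $\mu_{R^t\omega}$. By \eqref{4.2}, whenever $R^t\omega\in\mathcal A_C$ there are $\nu$ and $\psi$ as above, with $\nu$ a joining of $\mu_\omega$, for which
\[
|\langle m_t(T)Z_d,\psi\rangle_\nu|=|\langle m_t(T)Z,\psi\rangle_\nu|\ge1.
\]
Fix $\omega$, and approximate $Z_d$ to within $\frac12C^{-1/2}$ by a finite sum of nilcharacters. Lemma \ref{lem4.2} then shows that the last inequality fails for all large $t$. So almost every forward $R$-orbit visits $\mathcal A_C$ only finitely often, and Poincar\'e recurrence gives $\mu(\mathcal A_C)=0$. Hence $Z_d=0$ on almost every component. By induction this holds for every $d$, and therefore $\E(Z|\calZ_{m-1})=0$ in $L^2(\mu)$.

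\emph{Return to the torus.} Put $\Phi_0=Z^{[1/\rho]}-\E(Z^{[1/\rho]}|\calZ_{m-1})$. Then
\[
|\Phi_0|\le2/\rho,\qquad\|Z-\Phi_0\|_2\le\sqrt2\rho,\qquad|||\Phi_0|||_m=0.
\]
Consider the mean of the $m$-fold multiplicative difference of $\Phi_0$ along $T^{l_1},\ldots,T^{l_m}$, where $l_j$ is the difference of two independent uniform elements of $\{1,\ldots,L_j\}$. As the $L_j$ tend to infinity in turn, this mean tends to $|||\Phi_0|||_m^{2^m}$. Fix the $L_j$ so that it is less than $\eta^{2^m}$. This strict inequality persists for a sufficiently close continuous approximation $\Phi$ to $\Phi_0$ with $|\Phi|\le2/\rho$.

Put $\phi(\bfalp)=\Phi(\omega(\bfalp))$. For large $X$ in our subsequence, we have $\|F-\phi\|_2\le2\rho$ and
\[
\E_{l_1,\ldots,l_m}\int_{\T^J}\partial_{l_1/(2X)}\cdots\partial_{l_m/(2X)}\phi\d\bfalp<\eta^{2^m}.
\]
The average over any one $l_j$ is the squared $L^2$ norm of an average of translates in $\alpha_1$. This does not increase when we average over all such translates instead. Making the replacement for each $j$, we find that $\|\phi\|_{U^m}<\eta$. Finally, convolve $\phi$ in $\alpha_1$ with a de la Vall\'ee Poussin kernel. The kernel has degree at most $2X$ and $L^1$ norm at most $3$, and it fixes $F$. The resulting function is the required $\phi_X$.
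\end{proof}

\section{Cancellation via non-commuting shifts}
Fix $H\in\mathbb N$. Call a function $\phi$ on $\T^k$ \emph{$(N,\sigma)$-stable} if $|\phi|\le1$ and, for each integer $t$ with $|t|\le H$, there is a character $\chi$ of $\T^k$ with $\|\phi\circ e^{tN}-\chi\phi\|_2\le\sigma$. A \emph{$\sigma$-family} $\mathcal F$ consists of a finite set $\calS$ of generators and an $(N,\sigma)$-stable function $\phi_N$ for each $N\in\calS$. We put
\[
\Lambda(\mathcal F)=\sup_\chi\Bigl|\int_{\T^k}\chi\prod_{N\in\calS}\phi_N\d\bfalp\Bigr|.
\]

Given $M\in\calS$ and $h\in\Z$, form a new family $\mathcal F_{M,h}$ as follows. Discard $\phi_M$. For each $N\ne M$, retain $\phi_N$ and adjoin $\overline{\phi_N\circ e^{hM}}$, which is stable for the generator $e^{-hM}Ne^{hM}$. Multiply together functions having the same generator. The result is a $2\sigma$-family.

\begin{lemma}\label{lem5.1}
One has $\Lambda(\mathcal F)^2\le\E_h\Lambda(\mathcal F_{M,h})+2\sigma$.
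\end{lemma}

\begin{proof}
Write $\Pi=\prod_{N\ne M}\phi_N$. Substituting $e^{tM}\bfalp$ for $\bfalp$, using the stability of $\phi_M$, and averaging over $t$, we find characters $\chi_t$ with
\[
\Bigl|\int\chi\phi_M\Pi\Bigr|\le\bigl\|\E_t\,\chi_t\cdot(\Pi\circ e^{tM})\bigr\|_2+\sigma.
\]
On expanding and changing variables, one sees that the square of this norm is at most $\E_h\sup_\chi|\int\chi\,\Pi\,\overline{\Pi\circ e^{hM}}|$.
\end{proof}

\begin{lemma}\label{lem5.2}
There is an integer $m=m(k)\ge2$ with the following property. Let $1/X\le\delta\le1$ and $H=\lfloor\delta X\rfloor$. Suppose that $\phi_i$ is $(N_i,\sigma)$-stable for $1\le i\le s$, and that $\phi_1$ is a trigonometric polynomial of degree $O(X)$ in $\alpha_1$. Then
\[
\sup_\chi\Bigl|\int_{\T^k}\chi\phi_1\cdots\phi_s\d\bfalp\Bigr|^{2^m}
\ll\sigma+\delta+H^{-1}+\delta^{-m}\|\phi_1\|_{U^m}.
\]
\end{lemma}

\begin{proof}
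Call a non-zero generator $A$ \emph{admissible} if $\ad^{k-1-\ell(A)}A\ne0$. This depends only on the leading superdiagonal of $A$. Call a family admissible if it contains $\phi_1$ with generator $N_1$, and $N-N_1$ is admissible for every other $N\in\calS$. By \eqref{3.2}, the given functions form an admissible $s\sigma$-family. Denote its value of $\Lambda$ by $\Lambda_0$.

Suppose that $\mathcal F$ is admissible, that $M\in\calS$ minimises $j=\ell(M-N_1)$, and that $j<k-1$. We claim that $\mathcal F_{M,h}$ is admissible for all but at most $|\calS|$ values of $h$. Write $M=N_1+A$, and consider any $N=N_1+A'\ne M$ in $\calS$. If $\ell(A')=j$, conjugating $N$ by $e^{hM}$ does not alter the leading superdiagonal of $A'$. Otherwise \eqref{3.3} applies, and shows that
\[
\ad^{k-2-j}(e^{-hM}Ne^{hM}-N_1)=\ad^{k-2-j}A'+h\ad^{k-1-j}A.
\]
This vanishes for at most one $h$. For every other $h$, the matrix in parentheses has level $j+1$ and is admissible. The argument includes the case $N=N_1$, so no new function acquires the generator $N_1$. The claim follows. By Lemma \ref{lem5.1}, we may thus choose $h$ so that $\mathcal F'=\mathcal F_{M,h}$ is admissible and
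\[
\Lambda(\mathcal F)^2\le\Lambda(\mathcal F')+2\sigma+|\calS|/H.
\]

We next show that, with suitable choices of $M$, boundedly many such steps lead to $j=k-1$. Let $W_l(\calS,M)$ be the number of distinct leading superdiagonals among the matrices $N-M$ of level $l$, with $N\in\calS$. Conjugation preserves leading superdiagonals, so the set $\calS'$ of generators of $\mathcal F'$ satisfies $W_l(\calS',M)=W_l(\calS,M)$.

Choose $M'\in\calS'$ to maximise $l_0=\ell(M'-M)$. Every element of $\calS'$ differs from both $N_1$ and $M$ at level at least $j$. If $l_0>j$, then $\ell(M'-N_1)=j$, which is minimal. If $l_0=j$, every element of $\calS'$ is a maximiser, and we may again take $\ell(M'-N_1)$ minimal. So $M'$ may be used at the next step. Replacing $M$ by $M'$ leaves $W_l$ unchanged for $l<l_0$, and reduces $W_{l_0}$ by one. Thus $(W_1,\ldots,W_{k-1})$ decreases lexicographically. After $n$ steps its entries are at most $2^ns$, and so K\"onig's lemma bounds the total number $n$ of steps in terms of $k$.

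We are left with generators $N_1$ and $N_1+\kappa_1E,\ldots,N_1+\kappa_lE$, where $l=O(1)$ and the $\kappa_i$ are non-zero integers. These commute. Eliminate the last $l$ of them by Lemma \ref{lem5.1}, now retaining the averages. Since $e^{h(N_1+\kappa E)}=e^{hN_1}(1+h\kappa E)$, the stability of $\phi_1$ gives
\[
\Lambda_0^{2^{n+l}}\ll\sigma+H^{-1}+\E_{h_1,\ldots,h_l}\sup_\chi
\Bigl|\int\chi\,\partial_{h_1\kappa_1\alpha_k}\cdots\partial_{h_l\kappa_l\alpha_k}\phi_1\d\bfalp\Bigr|.
\]
Let $\Psi(\mathbf z;\bfalp')$ be the fourth power of the $U^2(\T)$ norm of $\partial_{z_1}\cdots\partial_{z_l}\phi_1(\cdot,\bfalp')$. This norm bounds every Fourier coefficient, so the fourth power of the last average is at most
\begin{equation}\label{5.1}
\int_{\T^{k-1}}\E_{h_1,\ldots,h_l}\Psi(h_1\kappa_1\alpha_k,\ldots,h_l\kappa_l\alpha_k;\bfalp')\d\bfalp'.
\end{equation}

Outside a set of $\alpha_k$ of measure $O(\delta)$, the points $h\kappa_i\alpha_k$ $(|h|<H)$ are $X^{-1}$-separated for each $i$. Now $\Psi$ is a non-negative trigonometric polynomial of degree $O(X)$ in each $z_i$. By Gallagher's lemma and Bernstein's inequality, its sum over $X^{-1}$-separated values of $z_i$ is at most $O(X)$ times its integral. Hence \eqref{5.1} is
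\[
\ll\delta+(X/H)^l\|\phi_1\|_{U^{l+2}}^{2^{l+2}}.
\]
The lemma follows on taking $m$ to be an upper bound for $n+l+2$.
\end{proof}

\begin{lemma}\label{lem5.3}
For each fixed $A\ge1$, one has
\[
\lim_{X\to\infty}\sup_\chi\Bigl|\int_{\T^k}\chi F_1F_2^{[A]}\cdots F_s^{[A]}\d\bfalp\Bigr|=0.
\]
\end{lemma}

\begin{proof}
Fix $0<\rho<1$, and apply Lemma \ref{lem4.3} with $J=\{1,\ldots,k\}$ and with $m$ as in Lemma \ref{lem5.2}. Put
\[
\phi(\bfalp)=\phi_X(c_{11}\alpha_1,\ldots,c_{1k}\alpha_k),\qquad
\widetilde\phi=H_1^{-1}\sum_{t=1}^{H_1}V_{1,t}\phi,\qquad H_1=\lfloor\rho^2X\rfloor.
\]
By \eqref{3.1}, we have $\|F_1-\widetilde\phi\|_2\ll\rho$. The operator $V_{1,t}$ translates and modulates in $\alpha_1$, and acts on $\bfalp'$ by an automorphism. It therefore preserves the $U^m$ norm, and $\|\widetilde\phi\|_{U^m}\to0$. Also, the function $\widetilde\phi$ has degree $O(X)$ in $\alpha_1$.

Take $H=\lfloor\delta X\rfloor$. The group law for $V_{1,t}$ shows that $\rho\widetilde\phi/6$ is $(N_1,O(\delta\rho^{-2}))$-stable. Truncation is $1$-Lipschitz and commutes with unimodular factors, so by \eqref{3.1} the function $F_i^{[A]}/A$ is $(N_i,O(\delta^{1/2}))$-stable. Apply Lemma \ref{lem5.2}, and let $X\to\infty$ and then $\delta\to0$. We see that the assertion holds with $\widetilde\phi$ in place of $F_1$. Restoring $F_1$ costs $O(\rho A^s)$, and $\rho$ is arbitrary.
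\end{proof}

\section{The Hardy--Littlewood dissection}
We use one dissection for both theorems. Put $L=X^{1/(10r)}$, and let $\grP\subseteq\T^r$ be the union of the disjoint boxes
\[
\|\alpha_j-a_j/q\|\le LX^{-k_j}\quad(1\le j\le r),
\]
with $1\le\bfa\le q\le L$ and $(q,a_1,\ldots,a_r)=1$. Let $\grp$ be the complement of $\grP$. Note that $\mes\grP\ll L^{2r+1}X^{-K}$.

We need only a weak estimate of Weyl type (see \cite[Theorem 5.1]{Bak}). For every $\theta>0$ there is $\tau>0$ such that, whenever
\begin{equation}\label{6.1}
\Bigl|\sum_{1\le x\le X}e(\beta_1x+\ldots+\beta_kx^k)\Bigr|>X^{1-\tau},
\end{equation}
some natural number $q\le X^\theta$ satisfies $\|q\beta_j\|\le X^{\theta-j}$ for all $j$.

\begin{lemma}\label{lem6.1}
Under the hypotheses of Theorem \ref{thm1}, one has uniformly in $\bfh$ that
\[
\int_\grp F_1\cdots F_s\,e(-\bfalp\cdot\bfh)\d\bfalp=o(1).
\]
\end{lemma}

\begin{proof}
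Write $F^*=\max_i|F_i|$. By the estimate just recalled, there is $\tau\in(0,1/2)$ with $F^*\le X^{1/2-\tau}$ on $\grp$. Take $c$ from Lemma \ref{lem3.1}, and put $\theta=c/(2s+2c)$.

Consider the integral of $|F_1\cdots F_s|$ over the part of $\grp$ where $\lam<F^*\le2\lam$, with $\lam\ge1$. By Lemma \ref{lem2.1}, the points with $\min\{|F_1|,|F_2|\}\le\lam^{1-\theta}$ contribute $O(\lam^{\eps-\theta})$. By Lemma \ref{lem3.1}, the others contribute $O(\lam^{s-(1-\theta)(s+c)})=O(\lam^{-c/2})$. Summing over dyadic $\lam$, we obtain
\begin{equation}\label{6.2}
\lim_{A\to\infty}\limsup_{X\to\infty}\int_{\grp\cap\{F^*>A\}}|F_1\cdots F_s|\d\bfalp=0.
\end{equation}
Replacing $F_2,\ldots,F_s$ by their truncations changes the integral in the lemma by at most the integral in \eqref{6.2}. The range may then be extended to the whole torus, with error $O(A^s(\mes\grP)^{1/2})$. Now apply Lemma \ref{lem5.3}, and let $A\to\infty$.
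\end{proof}

\section{The major arc contribution}
When $\bfalp$ lies in the box of $\grP$ centred at $\bfa/q$, put $\beta_j=X^{k_j}(\alpha_j-a_j/q)$. By \cite[Theorem 7.2]{Vau},
\[
X^{-1/2}F_i(\bfalp)=q^{-1}S_i(q,\bfa)I_i(\bfbet)+O(L^2/X).
\]
Multiplying these relations and integrating, we find that
\begin{equation}\label{7.1}
\int_\grP F_1\cdots F_s\,e(-\bfalp\cdot\bfh)\d\bfalp
=\grJ_L(\bfh)\grS_L(\bfh)+O(L^{2r+3}/X),
\end{equation}
where the subscripts indicate truncation to $|\beta_j|\le L$ and $q\le L$. This holds in the setting of either theorem.

For the polynomial $\beta_1x+\ldots+\beta_kx^k$, the $u$-th moments of the oscillatory integral and of the normalised complete sum converge for $u>K+1$ and $u>K+2$ respectively \cite[Theorems 1.3 and 2.4]{ACK}. In Theorem \ref{thm1} we have $s>K+2$. Also, the map $\bfalp\mapsto(c_{ij}\alpha_j)_j$ is invertible on $\R^k$ and has finite kernel on $(\Q/\Z)^k$. H\"older's inequality therefore shows that $\grJ(\bfh)$ and $\grS(\bfh)$ converge absolutely, and so uniformly in $\bfh$. The right hand side of \eqref{7.1} is thus $\grJ(\bfh)\grS(\bfh)+o(1)$. Theorem \ref{thm1} follows from \eqref{1.4} and Lemma \ref{lem6.1}.

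\section{Two linear equations: the proof of Theorem 1.2}
Now write $\bfalp=(\bfbet,\alpha)\in\T^2\times\T$, and put
\[
g(\beta,\alpha)=X^{-1/2}\sum_{1\le x\le X}e(\beta x+\alpha x^3),\qquad
L_i(\bfbet)=c_{i1}\beta_1+c_{i2}\beta_2,\qquad a_i=c_{i3}.
\]
Thus $F_i=g(L_i(\bfbet),a_i\alpha)$. For $i\ne j$, the map $(L_i,L_j)$ preserves measure on $\T^2$. No shifts are needed here, and the main task is to prove \eqref{6.2}. We use the bounds
\begin{equation}\label{8.1}
\int_{\T^2}|g|^6\ll1\quad\text{and}\quad\int_{\T^2}|g|^8\ll X^{1/3+\eps},
\end{equation}
due respectively to Vaughan and Wooley \cite{VW} and to Wooley \cite{Woo2015}.

Expand $|g(\beta,\alpha)|^2=\sum_{|h|<X}r_h(\alpha)e(\beta h)$, so that $r_h(\alpha)=X^{-1}\sum_xe(\alpha((x+h)^3-x^3))$. Then
\[
M(\alpha):=\int_\T|g(\beta,\alpha)|^4\d\beta=\sum_h|r_h(\alpha)|^2=2-X^{-1}+\Upsilon(\alpha).
\]
Here $X^2\Upsilon(\alpha)$ is a sum of terms $e(3\alpha h_1h_2y)$ over distinct triples of non-zero integers of size $O(X)$. The divisor bound gives $\|\Upsilon\|_2^2\ll X^{\eps-1}$. Call $\alpha$ \emph{regular} if $M(a_i\alpha)\le3$ for every $i$.

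\begin{lemma}\label{lem8.1}
Put $c=1/100$, let $\lam\ge1$, and let $i,j,l$ be distinct. The set of $\bfalp$ for which $\alpha$ is regular and $\min\{|F_i|,|F_j|,|F_l|\}>\lam$ has measure $O(\lam^{-10-c})$.
\end{lemma}

\begin{proof}
Let $u_i$ be the indicator function of $\{\beta:|g(\beta,a_i\alpha)|>\lam\}$, and let $\pi_i(\alpha)$ be its mean. Then $\pi_i\le3\lam^{-4}$ for regular $\alpha$. By \eqref{8.1}, moreover,
\[
\int_\T\pi_i\d\alpha\ll\min\{\lam^{-6},X^{1/3+\eps}\lam^{-8}\}.
\]
The measure in question is at most the integral of $\pi_i\pi_j$ over regular $\alpha$. This is acceptable when $\lam>X^{1/5}$, so suppose that $\lam\le X^{1/5}$.

Put $\gamma=\lam^{-2-c}$, and let $n(\alpha)$ count the integers $h$ with $|r_h(a_l\alpha)|>\gamma$. We claim that
\begin{equation}\label{8.2}
n(\alpha)\ll\lam^{4-2c}\quad\text{outside a set of measure }O(\lam^{-2-c}).
\end{equation}
For $h\ne0$, the divisor bound gives $\|r_h\|_4^4\ll X^{\eps-2}$. Hence the non-zero $h$ contribute $O(\gamma^{-4}X^{\eps-1})$ to the mean of $n(\alpha)$, and \eqref{8.2} follows when $\lam\le X^{1/7}$.

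When $X^{1/7}<\lam\le X^{1/5}$, put $R=X^\eps\gamma^{-2}$ with $\eps$ small, so that $X^{1/2}\le R\le X^{5/6}$. If $h\ne0$ is counted by $n(\alpha)$, then Dirichlet's theorem and the quadratic case of Weyl's inequality give $1\le d\le R$ with $\|3a_lhd\alpha\|\le RX^{-2}$. Outside a set of measure $O(X^{-2/3})$, there are coprime $a$ and $q$ with $|\alpha-a/q|\le q^{-2}$ and $X^{7/6}<q\le X^{11/6}$. Counting the values of $3a_lhd$ in blocks of length $q$, we then obtain
\[
n(\alpha)\ll X^\eps(XR/q+1)(qRX^{-2}+1)\ll RX^{\eps-1/6}\ll\lam^{4-2c}.
\]
This completes the proof of \eqref{8.2}.

There is a primitive integral relation $p_1L_i+p_2L_j+p_3L_l=0$, and $p_1p_2p_3\ne0$. For fixed regular $\alpha$, the relevant set of $\bfbet$ has measure at most
\[
\lam^{-2}\int_{\T^2}u_i(L_i)u_j(L_j)|F_l|^2\d\bfbet
=\lam^{-2}\sum_h\widehat u_i(p_1h)\widehat u_j(p_2h)r_{p_3h}(a_l\alpha).
\]
Separate the terms with $|r_{p_3h}|>\gamma$. By Parseval's identity and Cauchy's inequality, the right hand side is at most
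\[
\lam^{-2}\bigl(\gamma(\pi_i\pi_j)^{1/2}+\pi_i\pi_j(3n(\alpha))^{1/2}\bigr).
\]
Its integral over the regular $\alpha$ satisfying the bound in \eqref{8.2} is $O(\lam^{-10-c})$. The remaining regular $\alpha$ contribute $O(\lam^{-8}\cdot\lam^{-2-c})$.
\end{proof}

We can now prove \eqref{6.2}. If two of the sums $X^{1/2}F_i$ satisfy \eqref{6.1}, with $\theta$ small, then $\bfalp\in\grP$. On $\grp$, therefore, at most one $|F_i|$ exceeds $X^{1/2-\tau}$, and
\[
|F_1\cdots F_{10}|\le X^{1-2\tau}\sum_{i\ne j}|F_iF_j|^4.
\]
For irregular $\alpha$ we have $\max_iM(a_i\alpha)\le3\max_i|\Upsilon(a_i\alpha)|$. Such $\alpha$ thus contribute $O(X^{1-2\tau}\|\Upsilon\|_2^2)=o(1)$.

For regular $\alpha$, let $\lam_1\ge\lam_2\ge\lam_3$ be the dyadic sizes of the three largest of the numbers $1+|F_i|$. The integrand is $O(\lam_1\lam_2\lam_3^8)$. By \eqref{8.1} and Lemma \ref{lem8.1}, the corresponding set has measure $O(\min\{\lam_1^{-6}\lam_2^{-4},\lam_3^{-10-c}\})$. Its contribution is therefore
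\[
\ll\min\{(\lam_3/\lam_1)^5,(\lam_1/\lam_3)^2\lam_3^{-c}\}\le\lam_1^{-c/2}.
\]
Summing over dyadic values with $\lam_1\gg A$ gives \eqref{6.2}.

Next we establish the analogue of Lemma \ref{lem5.3}. Take $J=\{1,3\}$ and $m=9$ in Lemma \ref{lem4.3}, and replace $F_1$ by $\phi_X(L_1(\bfbet),a_1\alpha)$, at a cost of $O(\rho A^9)$. The function $F_i^{[A]}$ is invariant under $\bfbet\mapsto\bfbet+z(c_{i2},-c_{i1})$ for $z\in\T$. When $i\ne1$, this translation changes $L_1$ by a non-zero integral multiple of $z$. Nine applications of Cauchy's inequality, one in each of these directions, remove the truncated factors and the character, and give
\[
\Bigl|\int_{\T^3}\chi\,\phi_X(L_1(\bfbet),a_1\alpha)F_2^{[A]}\cdots F_{10}^{[A]}\d\bfalp\Bigr|
\le A^9\|\phi_X\|_{U^9}=o(1).
\]
The minor arc estimate of Lemma \ref{lem6.1} now follows as before.

In view of \eqref{7.1}, it remains to check absolute convergence. For rational $\beta$ and $\alpha$, let $\sigma(\beta,\alpha)$ be the mean of $e(\beta x+\alpha x^3)$ over a period, and for real arguments let $I(\beta,\alpha)=\int_0^1e(\beta x+\alpha x^3)\d x$. On grouping the ten factors in pairs and applying H\"older's inequality, it suffices to show that
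\[
\sum_{\alpha\in\Q/\Z}\Bigl(\sum_{\beta\in\Q/\Z}|\sigma(\beta,\alpha)|^5\Bigr)^2
\quad\text{and}\quad
\int_\R\Bigl(\int_\R|I(\beta,\alpha)|^5\d\beta\Bigr)^2\d\alpha
\]
are finite. If $\alpha$ has denominator $q$, then $\sigma(\beta,\alpha)=0$ unless $q\beta\in\Z$, and orthogonality gives
\[
\sum_\beta|\sigma(\beta,\alpha)|^4\le q^{-2}\,\#\{h_1,h_2\bmod q:q\mid6h_1h_2\}\ll q^{\eps-1}.
\]
The series is therefore dominated by $\sum_qq^{\eps-3/2}$. Finally, \cite[Theorem 7.3]{Vau} gives $I(\beta,\alpha)\ll(1+|\alpha|)^{-1/3}$, so by Plancherel's theorem the inner integral is $O((1+|\alpha|)^{-1})$. This completes the proof of Theorem \ref{thm2}.

\end{document}
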